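\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fX}{\mathfrak X}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RigDA}{\mathbf{RigDA}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sw}{sw}

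\title{Convergence of Gauss--Manin connections and wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass{Primary 12H25, 14G22; Secondary 14F20, 14F42}
\keywords{Gauss--Manin connection, radius of convergence, wild ramification, rigid analytic motives}

\begin{abstract}
We prove that the generic radii of convergence of the Gauss--Manin connection of a smooth proper $p$-adic family are given by the wild ramification of its $\ell$-adic cohomology, with no assumption on the reduction. This holds for the alternating sum of the cohomology of any family, and in each degree whose K\"unneth projector is algebraic. In the second case the connection has a full set of solutions on an open polydisc if and only if the $\ell$-adic local system is constant on it. This determines the radius of convergence at every classical point for families of curves, projective surfaces, abelian varieties and complete intersections.
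\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The problem of finding where the solutions of a Picard--Fuchs equation converge $p$-adically goes back to Dwork. If the family has a smooth proper model over a smooth formal base, they converge on every residue polydisc (see \cite{Ogus}). Without such a model they may stop converging long before they meet a singularity. For example, the elliptic curves $y^2=x^3-x-t$ are smooth on the $3$-adic disc $|t|<3^{3/2}$, but their Picard--Fuchs equation has radius of convergence $1$ at the origin. The general theory \cite{Bal,Ked,PP} describes how such radii vary along a curve. It does not express their values in terms of the family.

For a family of relative dimension zero, that is, for a finite \'etale cover, the radii are governed by wild ramification \cite{DR,BP}. Over a base of characteristic $p$ there are also comparisons between differential and Galois conductors \cite{Tsu,Crew,Mat,Xiao}. In mixed characteristic and positive relative dimension, the independence of $\ell$ predicted by Fontaine \cite{Fon} leads one to ask whether the radii are governed by the ramification of the $\ell$-adic cohomology, for $\ell\neq p$. The closest results we know concern alternating traces of Galois actions. Ochiai \cite{Och} compares $\ell$-adic and $p$-adic representations for algebraic varieties over a local field. Vidal \cite{Vid} and Lu--Zheng \cite{LZ} compare the primes $\ell\ne p$ over more general residue fields. For the $\ell$-adic cohomology of rigid spaces see \cite{Mie,Wu}. We are not aware of an earlier comparison with the radii of the Gauss--Manin connection.

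This paper gives such a comparison, over a base of any dimension and for families which need not be algebraic. Let $U$ be an affinoid with a smooth connected formal model, and let $D$ be the open unit polydisc around Dwork's generic point $\delta$ of $U$. The family itself is not required to have good reduction. We prove the following.

\begin{thm*}[\ref{thm:main}]
Let $Y\to U$ be smooth and proper. There is a finite \'etale cover of $D$ by an open polydisc, Galois under a $p$-group $I$, on which the Gauss--Manin connections and the $\ell$-adic local systems of $Y$, for all $\ell\neq p$, are constant. Each $g\in I$ acts on all these cohomologies through a single endomorphism of the motive of $Y_\delta$. In particular
\[
\sum_i(-1)^i\Tr\bigl(g\mid H^i_{\dR}(Y_\delta)\bigr)=\sum_i(-1)^i\Tr\bigl(g\mid H^i(Y_\delta,\Q_\ell)\bigr)\in\Q .
\]
\end{thm*}

On the right, $I$ acts as wild inertia. The theorem has three consequences.
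\begin{enumerate}
\item On a curve, the convergence polygon of the connection at a point of type $2$ equals the $\ell$-adic ramification polygon (Corollary \ref{cor:polygon}).
\item On any open polydisc, the connection is constant if and only if the $\ell$-adic local system is constant, and this can be tested modulo a single $\ell$ (Theorem \ref{thm:disc}).
\item The radius of convergence of the Gauss--Manin connection of an abelian scheme is the radius on which its $\ell$-torsion points are analytic (Corollary \ref{cor:ab}).
\end{enumerate}
The main theorem and (3) are unconditional, and so is (1) for alternating sums. For (1) and (2) in a single degree we need the corresponding K\"unneth projector on the fibers. It is known for curves, projective surfaces, abelian varieties, complete intersections and their products, and in degree one for all smooth projective varieties. We do not know how to remove this hypothesis in general.

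The proof rests on a rigidity property: on the polydisc covering $D$, the motive of the family is constant over each closed subpolydisc. We check this on motives of good reduction by lifting from the special fiber, and extend it by homotopy invariance. The control of rigid analytic motives by special fibers is due to Ayoub \cite{Ayoub} and is developed in \cite{AGV,BGV,Sch}. We use the $\ell$-adic realization of Bambozzi--Vezzani \cite{BV} and the de Rham realization of \cite{VezMW,LBV}. The passage from generic to classical points is Dwork's transfer argument. For a counterpart of the constancy statement in $p$-adic Hodge theory, see Ohkubo's monodromy theorem \cite{Ohk}.

Section \ref{sec:prelim} fixes the notation and collects the results on motives that we use. Section \ref{sec:main} proves the main theorem in two steps: rigidity in Section \ref{sub:rig} and the comparison of traces in Section \ref{sub:comp}. Section \ref{sec:app} contains the applications.

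\section{Generic polydiscs and motives}\label{sec:prelim}

We use the following conventions.
\begin{itemize}
\item $K$ is an algebraically closed complete non-Archimedean field of characteristic $0$ and residue characteristic $p>0$. The letter $\ell$ denotes a prime different from $p$.
\item Rigid analytic varieties are regarded as adic spaces, and $\pi_1$ classifies finite \'etale covers.
\item The index $\nu$ is either a prime $\ell$ or the symbol $\dR$. For $Z$ smooth and proper over an algebraically closed complete field, $H^i_\nu(Z)$ is $H^i(Z,\Q_\ell)$ or $H^i_{\dR}(Z)$ accordingly.
\item Let $f\colon Y\to S$ be smooth and proper, with $S$ smooth. We write $\cH^i_{\dR}$ for $R^if_*\Omega^\bullet_{Y/S}$ with its Gauss--Manin connection. These coherent sheaves are locally free, since they carry a connection, and so they commute with base change.
\item The sheaves $R^if_*\Z/\ell^m$ are finite locally constant and commute with base change \cite[Corollary 6.2.3 and Theorem 4.1.1]{Huber}. We write $T^i_\ell$ for the resulting lisse $\Z_\ell$-sheaf modulo torsion, and put $\cH^i_\ell=T^i_\ell\otimes\Q$.
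\end{itemize}
We keep the same symbols for the pullbacks of these objects.

\begin{defn}
Let $S$ be smooth and connected over an algebraically closed complete field. We let $\Sol^i_{\dR}(S)$ be the space of horizontal sections of $\cH^i_{\dR}$, and we put $\Sol^i_\ell(S)=H^0(S,T^i_\ell)\otimes\Q$. For a classical point $s$, the evaluation map
\[
\Sol^i_\nu(S)\to H^i_\nu(Y_s)
\]
is injective. We say that $\cH^i_\nu$ is \emph{constant} on $S$ if it is bijective. We use the same word for other connections and local systems.
\end{defn}

This condition does not depend on $s$: it says that the connection, or the local system, is trivial. It can be checked on an increasing open cover by connected subspaces.

Let $\fU=\Spf A$ be a smooth affine formal $\cO_K$-scheme with irreducible special fiber, and let $U$ be its generic fiber. The supremum norm of $A[1/p]$ is multiplicative, with unit ball $A$ and values in $|K|$. We denote by $F$ the completion of the fraction field, and by $C$ a completed algebraic closure of $F$. Thus $|C^\times|=|K^\times|$. The inclusion $A\subset\cO_C$ defines a classical point $\delta$ of $U_C$, the \emph{generic point}.

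\begin{defn}
The \emph{generic polydisc} $D\subset U_C$ of $\fU$ is the tube of the reduction of $\delta$. For $\varpi\in K$ with $0<|\varpi|<1$ we let $B(\varpi)\subset D$ be the locus where $|h-h(\delta)|\le|\varpi|$ for all $h\in A$.
\end{defn}

\'Etale coordinates on $\fU$ near the reduction of $\delta$ identify $D$ with the open unit polydisc over $C$ centered at $\delta$. They identify $B(\varpi)$ with the closed polydisc of radius $|\varpi|$. Replacing $\fU$ by a non-empty affine open changes none of $F$, $D$ and $B(\varpi)$.

\begin{lemma}\label{lem:factor}
The map $A\to\cO^+(B(\varpi))$ extends uniquely to a continuous $\cO_K$-algebra map $\cO_F\to\cO^+(B(\varpi))$. Modulo $\varpi$, this extension agrees with the inclusion $\cO_F\subset\cO_C\subset\cO^+(B(\varpi))$.
\end{lemma}
\begin{proof}
The ring $\cO_F$ is the $\varpi$-adic completion of the ring of fractions $a/h$ with $a,h\in A$ and $|h|=1$. The image of such an $h$ is congruent modulo $\varpi$ to $h(\delta)\in\cO_C^\times$. As $\cO^+(B(\varpi))$ is $\varpi$-adically complete, this image is a unit and the map extends. The congruence holds on $A$, hence on the fractions and on their completion.
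\end{proof}

In particular $D\to U$ factors through $\Spa F$. Let $L\subset C$ be a finite Galois extension of $F$. Then $D\times_{\Spa F}\Spa L$ is a $\Gal(L/F)$-torsor over $D$, and the inclusion $L\subset C$ defines a point $\delta_L$ of it above $\delta$.

\begin{defn}
We denote by $D_L$ the connected component of $D\times_{\Spa F}\Spa L$ which contains $\delta_L$.
\end{defn}

We write $\RigDA(S)$ for the category of \'etale rigid analytic motives over $S$ with rational coefficients, and $M_S(Y)$ for the motive of a smooth $S$-space $Y$. It is an idempotent complete monoidal triangulated category. We follow \cite{AGV}, where the morphisms between bases need not be of finite type. The next proposition lists everything we need about these categories.

\begin{prop}\label{prop:recall}
The following statements hold.
\begin{enumerate}
\item\label{funct} A morphism $h\colon S'\to S$ induces a triangulated functor $h^*$, compatibly with composition, with $h^*M_S(Y)=M_{S'}(Y\times_SS')$. If $h$ is smooth, then $h^*$ has a left adjoint $h_\sharp$ with $h_\sharp M_{S'}(Y')=M_S(Y')$.
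\item\label{htpy} If $\pi\colon B\to\Spa C$ is a closed polydisc, then $\pi^*$ is fully faithful.
\item\label{gen} Let $Y$ be a smooth, quasi-compact and separated variety over $F$. There is a finite Galois extension $L/F$ such that $M_L(Y_L)$ lies in the thick subcategory generated by the motives $M_L(\fX_\eta)$, where $\fX$ runs over the smooth affine formal $\cO_L$-schemes.
\item\label{dual} The motives of smooth, quasi-compact and separated varieties over $C$ are compact. The compact objects of $\RigDA(C)$ are dualizable, and the unit object has endomorphism ring $\Q$.
\item\label{real} On the compact objects of $\RigDA(C)$ there are contravariant $\Q$-linear monoidal realization functors $H^*_\ell$ and $H^*_{\dR}$, with values in finite-dimensional graded vector spaces over $\Q_\ell$ and $C$. For $Y$ as in \eqref{dual}, $H^*_\ell(M_C(Y))$ is the $\ell$-adic cohomology of $Y$, functorially in $Y$. If $Y$ is the completion of a smooth dagger space $Y^\dagger$, then $H^*_{\dR}(M_C(Y))$ is the de Rham cohomology of $Y^\dagger$, functorially in $Y^\dagger$.
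\end{enumerate}
\end{prop}
\begin{proof}
For \eqref{funct} see \cite[Section 2.2]{AGV}. The projection formula and homotopy invariance give $\pi_\sharp\pi^*N\cong N\otimes M_C(B)\cong N$, which proves \eqref{htpy}.

With rational coefficients, the categories with and without transfers over our fields agree \cite{VezDADM}. By \cite[Th\'eor\`eme 2.5.34]{Ayoub}, the compact object $M_F(Y)$ lies in the thick subcategory generated by the motives of finitely many quasi-compact varieties of potentially good reduction. Choose a finite Galois extension over which these varieties have good reduction, and apply Mayer--Vietoris to affine covers of their models. This gives \eqref{gen}.

The compact objects are generated by twists of motives of smooth projective varieties \cite[Th\'eor\`eme 2.5.35]{Ayoub}, so they are dualizable. By cancellation \cite[Th\'eor\`eme 2.5.38]{Ayoub}, endomorphisms of the unit can be computed among effective motives. There, maps from $M_C(Y)$ to shifts of the unit compute the rational cohomology of the Berkovich space of $Y$ \cite{VezBerk}. Taking a point for $Y$ gives \eqref{dual}.

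For \eqref{real} see \cite[Theorem 3.2 and Remark 3.3]{BV} in the $\ell$-adic case, and \cite{VezMW} and \cite[Section 4]{LBV} in the de Rham case.
\end{proof}

\section{The Comparison Theorem}\label{sec:main}

In this section we fix $\fU$ as above and a smooth proper morphism $f\colon Y\to U$. We let $Z=Y_\delta$ be the fiber over the generic point, a smooth proper variety over $C$.

\begin{thm}\label{thm:main}
There is a finite Galois extension $L/F$, whose inertia group we denote by $I$, with the following properties.
\begin{enumerate}
\item\label{m1} The group $I$ is a $p$-group, $D_L$ is an open polydisc, and $D_L\to D$ is Galois with group $I$.
\item\label{m2} For all $i$ and $\nu$, the object $\cH^i_\nu$ is constant on $D_L$. Hence $I$ acts on $H^i_\nu(Z)\cong\Sol^i_\nu(D_L)$, the isomorphism being evaluation at $\delta_L$.
\item\label{m3} For each $g\in I$ there is $\gamma_g\in\End(M_C(Z))$ which induces the action of $g$ on $H^i_\nu(Z)$ for all $i$ and $\nu$.
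\item\label{m4} For each $g\in I$ and $u\in\End(M_C(Z))$, the sum
\[
\sum_i(-1)^i\Tr\bigl(g\circ u^*\mid H^i_\nu(Z)\bigr)
\]
is a rational number independent of $\nu$.
\end{enumerate}
\end{thm}

\begin{rmk}
The local system $\cH^i_\ell$ on $D$ is pulled back from the Galois representation $H^i_\ell(Z)$ of $F$. So for $\nu=\ell$ the action in \eqref{m2} is the usual action of the inertia group of $F$. This group is entirely wild, because $|F^\times|$ is divisible.
\end{rmk}

\subsection{Rigidity on generic polydiscs}\label{sub:rig}

We begin by showing that the covers $D_L$ are themselves generic polydiscs. This is what allows us to use homotopy invariance on them.

\begin{prop}\label{prop:cover}
Let $L\subset C$ be a finite Galois extension of $F$ with inertia group $I$.
\begin{enumerate}
\item There is a smooth affine formal $\cO_K$-scheme $\fU'$, with irreducible special fiber and completed function field $L$, whose generic point is $\delta_L$ and whose generic polydisc is $D_L$.
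\item The cover $D_L\to D$ is Galois with group $I$, and $I$ is a $p$-group.
\item The closed polydiscs $B'(\varpi)\subset D_L$ attached to $\fU'$ are stable under $I$ for $|\varpi|$ close to $1$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $G=\Gal(L/F)$. Consider the filtered colimit of the rings $A\langle1/h\rangle$, for $h\in A$ of norm $1$. It is henselian along $p$, and its $p$-adic completion is $\cO_F$. After inverting $p$, it therefore has the same finite \'etale algebras as $F$ \cite[Section 5.4]{GR}. Shrinking $\fU$, we may assume that $L=R'\otimes_RF$, where $R=A[1/p]$ and $R'$ is a finite \'etale $G$-Galois algebra over $R$.

Let $a\in R'$ have characteristic polynomial $T^m+c_1T^{m-1}+\dots+c_m$ over $R$. Then
\[
|a|_{\sup}=\max_j|c_j|_{\sup}^{1/j}=\max_j|c_j|_F^{1/j}=|a|_L .
\]
So the supremum norm of $R'$ is multiplicative, and its completed fraction field is $L$. Let $A'$ be its unit ball. Since $K$ is algebraically closed, $A'$ is finite over $A$ by the theorem of Grauert and Remmert \cite[Section 6.4]{BGR}. The ring $A'/\mathfrak m_KA'$ is a domain whose fraction field is the residue field of $L$. Its non-smooth locus has nowhere dense image in the special fiber of $\fU$. After shrinking $\fU$ once more, the flat formal scheme $\fU'=\Spf A'$ is thus smooth.

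The space $D\times_{\Spa F}\Spa L$ is the preimage of $D$ in $U'_C$. It is the disjoint union of the tubes of the finitely many points above the reduction of $\delta$. Each of these tubes is an open polydisc, hence connected. It follows that $D_L$ is the tube of the reduction of $\delta_L$, which proves (1). Note that the projection $D_L\to\Spa L$ agrees with the map of Lemma \ref{lem:factor} for $\fU'$, since the two agree on $A'$.

An element of $G$ preserves $D_L$ if and only if it fixes the reduction of $\delta_L$. This means that it acts trivially on $A'/\mathfrak m_KA'$, that is, that it lies in $I$. As $|L^\times|=|F^\times|$, the tame quotient of $I$ is trivial. This proves (2).

Finally, $A'$ is topologically finitely generated and $I$ is finite. For $|\varpi|$ close to $1$ the group $I$ therefore acts trivially on $A'/\varpi$, and then it preserves $B'(\varpi)$.
\end{proof}

From now on $L$ is an extension as in Proposition \ref{prop:recall}\eqref{gen} for the variety $Y_F=Y\times_U\Spa F$. We let $B=B'(\varpi)$ be one of the closed polydiscs in $D_L$, with structure maps
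\[
h\colon B\to\Spa L,\qquad \pi\colon B\to\Spa C.
\]
We put $Y_B=Y\times_UB$, and we write $\iota\colon Z\to Y_B$ for the inclusion of the fiber over $\delta_L$.

\begin{thm}[Rigidity on generic polydiscs]\label{thm:rig}
The motive $M_B(Y_B)$ lies in the essential image of $\pi^*$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:recall}\eqref{htpy}, the essential image of $\pi^*$ is a thick subcategory of $\RigDA(B)$. Hence the objects $M$ of $\RigDA(L)$ such that $h^*M$ lies in it form a thick subcategory. We have $M_B(Y_B)=h^*M_L(Y_L)$. By the choice of $L$, it suffices to consider $M=M_L(\fX_\eta)$ with $\fX$ smooth and affine over $\cO_L$.

There are two continuous $\cO_K$-algebra maps
\[
a,b\colon\cO_L\to\cO^+(B).
\]
The first is induced by $h$, and the second is the inclusion through $\cO_C$. By Lemma \ref{lem:factor}, applied to $\fU'$, they agree modulo $\varpi$. So the smooth affine formal schemes $a^*\fX$ and $b^*\fX$ over $\cO^+(B)$ are isomorphic modulo $\varpi$. By smoothness, this isomorphism lifts successively modulo all powers of $\varpi$, and by flatness the lift is an isomorphism. On generic fibers we obtain
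\[
h^*M_L(\fX_\eta)=M_B\bigl((a^*\fX)_\eta\bigr)\cong M_B\bigl((b^*\fX)_\eta\bigr)=\pi^*M_C\bigl((\fX_\eta)_C\bigr).\qedhere
\]
\end{proof}

The next corollary lets us work with realizations over $C$ alone.

\begin{cor}\label{cor:retraction}
There is a morphism $r\colon M_C(Y_B)\to M_C(Z)$ with $r\circ\iota=\id$.
\end{cor}
\begin{proof}
Choose an isomorphism $\varphi\colon M_B(Y_B)\to\pi^*N$. Let $r_0\colon M_C(Y_B)=\pi_\sharp M_B(Y_B)\to N$ be its adjoint. Then $\varphi=\pi^*(r_0)\circ\eta$, where the unit
\[
\eta\colon M_B(Y_B)\to\pi^*\pi_\sharp M_B(Y_B)=M_B(B\times_CY_B)
\]
is induced by $(f,\id)$. Now pull back along the section $\delta_L$ of $\pi$. The map $\eta$ becomes $\iota$, so $r_0\circ\iota=\delta_L^*\varphi$ is an isomorphism. We take $r=(\delta_L^*\varphi)^{-1}\circ r_0$.
\end{proof}

\subsection{The proof of the comparison}\label{sub:comp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
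Statement \eqref{m1} is contained in Proposition \ref{prop:cover}. We take $|\varpi|$ close enough to $1$ for $B$ to be stable under $I$. The group $I$ acts on $B$ by automorphisms over $D$, and therefore on $Y_B$ by automorphisms over $C$. There are four steps.

\emph{Step 1}: We construct $I$-equivariant maps
\[
\varepsilon\colon H^i_\nu(M_C(Y_B))\to\Sol^i_\nu(B)
\]
whose composition with evaluation at $\delta_L$ is $\iota^*$.

For $\nu=\ell$, we take the limit of the edge maps
\[
H^i(Y_B,\Z/\ell^m)\to H^0(B,R^if_*\Z/\ell^m)
\]
and invert $\ell$.

For $\nu=\dR$, note that $Y\times_UD_L$ is partially proper, being proper over an open polydisc. Partially proper spaces have a unique and functorial dagger structure \cite[Theorem 2.27]{GK}. This induces a dagger structure $Y_B^\dagger$ on $Y_B$ for which $\iota$ and the elements of $I$ are morphisms of dagger spaces. We take the composition
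\[
H^i_{\dR}(Y_B^\dagger)\to H^i(Y_B,\Omega^\bullet_{Y_B/C})\to H^0(B,\cH^i_{\dR}).
\]
Its image is horizontal. Indeed, the Gauss--Manin connection is the boundary map of the exact sequence of complexes
\[
0\to f^*\Omega^1_B\otimes\Omega^{\bullet-1}_{Y_B/B}\to\Omega^\bullet_{Y_B/C}/\bigl(f^*\Omega^2_B\wedge\Omega^{\bullet-2}_{Y_B/C}\bigr)\to\Omega^\bullet_{Y_B/B}\to0,
\]
and an absolute class lifts to the middle term.

In both cases $\varepsilon$ is natural for automorphisms of the family and for restriction to a fiber. For the proper space $Z$, overconvergent and ordinary de Rham cohomology agree. This gives the two required properties.

\emph{Step 2}: We prove \eqref{m2}. By Corollary \ref{cor:retraction}, the map $\iota^*$ is surjective. By Step 1, so is the evaluation $\Sol^i_\nu(B)\to H^i_\nu(Z)$. Thus $\cH^i_\nu$ is constant on $B$. The polydiscs $B$ exhaust $D_L$, so $\cH^i_\nu$ is constant on $D_L$. Moreover, restriction is an $I$-equivariant isomorphism $\Sol^i_\nu(D_L)\cong\Sol^i_\nu(B)$.

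\emph{Step 3}: We prove \eqref{m3}. Let $\gamma_g$ be the composition
\[
M_C(Z)\xrightarrow{\ \iota\ }M_C(Y_B)\xrightarrow{\ g\ }M_C(Y_B)\xrightarrow{\ r\ }M_C(Z).
\]
Take $v\in H^i_\nu(Z)$ and put $s=\varepsilon(r^*v)$. The value of $s$ at $\delta_L$ is $\iota^*r^*v=v$. By definition, $g\cdot v$ is then the value of $g^*s$ at $\delta_L$. Since $g^*s=\varepsilon(g^*r^*v)$, this value is
\[
\iota^*g^*r^*v=\gamma_g^*v .
\]

\emph{Step 4}: We prove \eqref{m4}. By Proposition \ref{prop:recall}\eqref{dual}, the endomorphism $u\circ\gamma_g$ of $M_C(Z)$ has a categorical trace, which is a rational number. Monoidal functors preserve traces, and the trace in graded vector spaces is the alternating one. For each $\nu$, this rational number is therefore the alternating trace of $(u\circ\gamma_g)^*=g\circ u^*$ on $H^*_\nu(Z)$.
\end{proof}

\section{Applications}\label{sec:app}

To separate the cohomological degrees we use the following condition.

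\begin{defn}
A smooth proper variety $Z$ over an algebraically closed complete extension of $K$ \emph{satisfies $(\mathrm C_i)$} if its motive has an endomorphism which, for every $\nu$, acts as the identity on $H^i_\nu(Z)$ and as zero on $H^j_\nu(Z)$ for $j\neq i$.
\end{defn}

\begin{rmk}\label{rmk:kunneth}
Suppose that $Z$ is the analytification of a smooth projective variety whose $i$-th K\"unneth projector is algebraic. In characteristic $0$, one cycle then represents the projector in de Rham cohomology and in every $\ell$-adic cohomology. Analytification of motives is compatible with the realizations, by \cite[Corollary 3.6]{BV} and by the functorial comparison of algebraic and analytic de Rham cohomology \cite{Kie}. So $Z$ satisfies $(\mathrm C_i)$.

This applies in all degrees to curves, projective surfaces, abelian varieties, complete intersections in projective space and their products. It applies for $i\le1$ to every smooth projective variety (see \cite{Kle}).
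\end{rmk}

If $Z=Y_\delta$ satisfies $(\mathrm C_i)$, then Theorem \ref{thm:main}\eqref{m4} shows that the character of $I$ on $H^i_\nu(Z)$ has rational values and does not depend on $\nu$.

\subsection{The convergence polygon}

We keep the notation of Section \ref{sec:main}.

\begin{prop}\label{prop:dim}
Let $S\subset D$ be a non-empty connected open subspace. The integer
\[
\sum_i(-1)^i\dim\Sol^i_\nu(S)
\]
does not depend on $\nu$. If $Z$ satisfies $(\mathrm C_i)$, neither does $\dim\Sol^i_\nu(S)$.
\end{prop}
\begin{proof}
Let $S'$ be a connected component of the preimage of $S$ in $D_L$, and let $J\subset I$ be its stabilizer. Then $S'\to S$ is Galois with group $J$. Galois descent and Theorem \ref{thm:main}\eqref{m2} give
\[
\Sol^i_\nu(S)=\Sol^i_\nu(S')^J=\Sol^i_\nu(D_L)^J=H^i_\nu(Z)^J .
\]
The dimension of this space is $|J|^{-1}\sum_{g\in J}\Tr(g\mid H^i_\nu(Z))$. We conclude by Theorem \ref{thm:main}\eqref{m4}.
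\end{proof}

Now let $Y\to X$ be a smooth proper family over a smooth curve, and let $x\in X$ be a point of type $2$. It is the Gauss point of an affinoid $U\subset X$ as in Section \ref{sec:prelim}. For $0<\rho\le1$, let $D(\rho)\subset D$ be the open disc of radius $\rho$ around $\delta$. We define a multiset $\mathcal R^i_\nu(x)$ of $\dim H^i_\nu(Z)$ numbers in $(0,1]$ by
\[
\#\{R\in\mathcal R^i_\nu(x): R\ge\rho\}=\dim\Sol^i_\nu(D(\rho)),
\]
and we put
\[
\sw^i_\nu(x)=-\sum_{R\in\mathcal R^i_\nu(x)}\log R.
\]

For $\nu=\dR$ these numbers are the intrinsic subsidiary radii at $x$ \cite[Section 11.9]{Ked}. For $\nu=\ell$ they are the breaks of the inertia representation, for the filtration by the images of the groups $\pi_1(D(\rho),\delta)$. This filtration is defined by connected components of tubes, as in the ramification theory of Abbes and Saito \cite{AS}.

\begin{cor}\label{cor:polygon}
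At each point $x$ of type $2$, the virtual multiset $\sum_i(-1)^i\mathcal R^i_\nu(x)$ and the conductor $\sum_i(-1)^i\sw^i_\nu(x)$ do not depend on $\nu$. If the geometric fiber at $x$ satisfies $(\mathrm C_i)$, then
\[
\mathcal R^i_{\dR}(x)=\mathcal R^i_\ell(x)\qquad\text{for every }\ell\neq p.
\]
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:dim} to the discs $D(\rho)$.
\end{proof}

\subsection{The radius of convergence at a classical point}

We now pass from generic polydiscs to arbitrary ones.

\begin{thm}\label{thm:disc}
Let $\Delta$ be an open polydisc over $K$, and let $Y\to\Delta$ be a smooth proper morphism whose geometric fibers satisfy $(\mathrm C_i)$. The following are equivalent.
\begin{enumerate}
\item[(a)] The Gauss--Manin connection $\cH^i_{\dR}$ is constant on $\Delta$.
\item[(b)] The local system $T^i_\ell$ is constant on $\Delta$ for every $\ell\ne p$.
\item[(c)] The finite local system $T^i_\ell/\ell$ is constant on $\Delta$ for one $\ell\ne p$.
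\end{enumerate}
\end{thm}
\begin{proof}
Write $\Delta$ as an increasing union of closed polydiscs $U_j$ centered at the origin, with radii in $|K^\times|$. Let $U_j^-\subset U_j$ be the open polydisc with the same radii, and let $D_j$ be the generic polydisc of $U_j$. The $U_j^-$ also cover $\Delta$.

An integrable connection or a finite local system which is constant on $\Delta$ is constant on every $D_j$. The converse follows from Lemma \ref{lem:transfer} below. The same equivalence holds for $T^i_\ell$, by considering its quotients $T^i_\ell/\ell^m$. It is therefore enough to prove the equivalence of (a), (b) and (c) with $\Delta$ replaced by $D_j$.

Apply Theorem \ref{thm:main} to the family over $U_j$. Constancy on $D_j$ means that $I$ acts trivially, and this can be read from the character. Since the characters of $I$ on the spaces $H^i_\nu(Z)$ coincide, (a) is equivalent to the constancy of $T^i_\ell$ for any given $\ell$.

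Finally, let $b$ be the rank of $T^i_\ell$. The kernel of $\GL_b(\Z_\ell)\to\GL_b(\Z/\ell)$ is a pro-$\ell$ group, while $I$ is a $p$-group. So $I$ acts trivially on the stalk of $T^i_\ell$ if and only if it acts trivially modulo $\ell$.
\end{proof}

It remains to prove the lemma. It is Dwork's transfer principle (see \cite[Section 9.6]{Ked}), and we include the argument in several variables.

\begin{lemma}\label{lem:transfer}
Let $U$ be the closed unit polydisc over $K$, let $D$ be its generic polydisc, and let $U^-$ be the open unit polydisc. If a vector bundle with integrable connection on $U$, or a finite local system on $U$, is constant on $D$, then it is constant on $U^-$.
\end{lemma}
\begin{proof}
Vector bundles on $U$ are free \cite{Lut}. Choose a basis. There are matrices $G_\alpha$ over $\cO(U)$, indexed by multi-indices, such that horizontal sections satisfy $\partial^\alpha y=G_\alpha y$. The normalized formal fundamental solution at a point $a$ is
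\[
\sum_\alpha G_\alpha(a)\,\frac{(t-a)^\alpha}{\alpha!}.
\]
By assumption, the series at $a=\delta$ converges for $|t-\delta|<1$. Since $|G_\alpha(0)|\le|G_\alpha|_{\sup}=|G_\alpha(\delta)|$, the series at $a=0$ converges on $U^-$.

A finite local system is represented by a finite \'etale cover $q\colon W\to U$. The horizontal sections of $q_*\cO_W$ are the locally constant functions on $W$. Over a smooth connected base with algebraically closed ground field, the cover thus splits if and only if this connection is constant. The second case now follows from the first.
\end{proof}

Applying Theorem \ref{thm:disc} to the polydiscs centered at a given point, we get the answer to the problem of the introduction.

\begin{cor}\label{cor:radius}
Under the hypotheses of Theorem \ref{thm:disc}, let $a\in\Delta(K)$ and $\ell\neq p$. The radius of convergence of $\cH^i_{\dR}$ at $a$, measured inside $\Delta$, is the radius of the largest open polydisc around $a$ in $\Delta$ over which the finite \'etale cover $T^i_\ell/\ell$ splits. In particular, the latter radius does not depend on $\ell$.\qed
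\end{cor}

\subsection{Abelian schemes and hyperelliptic curves}

For these families the finite cover is explicit.

\begin{cor}\label{cor:ab}
Let $\Delta$ be an open polydisc over $K$.
\begin{enumerate}
\item Let $\mathcal A\to\Delta$ be a family of abelian varieties and let $\ell\ne p$. The connection $\cH^1_{\dR}$ is constant if and only if $\mathcal A[\ell]\to\Delta$ splits.
\item Suppose that $p$ is odd. Let $\Phi\in\cO(\Delta)[x]$ be monic of odd degree at least $3$, with invertible discriminant. The connection $\cH^1_{\dR}$ of the smooth projective curves $y^2=\Phi(x)$ is constant if and only if $\Phi$ is a product of linear factors over $\cO(\Delta)$.
\end{enumerate}
\end{cor}
\begin{proof}
The fibers satisfy $(\mathrm C_1)$ by Remark \ref{rmk:kunneth}, so Theorem \ref{thm:disc} applies. In (1), the local system $T^1_\ell/\ell$ is dual to $\mathcal A[\ell]$. In (2) we take $\ell=2$. The $2$-torsion of the Jacobian is the group of subsets of even cardinality of the set of roots of $\Phi$, and the permutations of the roots act faithfully on it.
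\end{proof}

\begin{exm}
Let $p$ be odd, with $|p|=1/p$, and consider the curves $y^2=x^p-x-t$. They are smooth on the disc $|t|<p^{p/(p-1)}$. The polynomial $x^p-x-t$ splits over $\Z_p[[t]]$ by Hensel's lemma, hence over the disc $|t|<1$. It does not split over the closed unit disc, because its reduction is irreducible. So the Gauss--Manin connection has radius of convergence exactly $1$ at the origin.

For $p=3$ one can compare this with a direct computation. The Picard--Fuchs equation has the solution
\[
{}_2F_1\Bigl(\tfrac1{12},\tfrac5{12};\tfrac12;\tfrac{27}{4}t^2\Bigr)=\sum_m\frac{(1/12)_m\,(5/12)_m}{(1/2)_m\,m!}\Bigl(\frac{27}{4}\Bigr)^mt^{2m}.
\]
Its $m$-th coefficient has $3$-adic valuation $-2m-m+3m+O(\log m)=O(\log m)$, so the series has radius of convergence $1$.
\end{exm}

\end{document}
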